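\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\curl}{\mathbf{curl}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\tep}{\tilde\epsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
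\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{H\"older stable determination of almost every penetrable electromagnetic scatterer from time domain data on an arbitrarily small aperture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

We consider the recovery of a variable permittivity from time dependent electromagnetic fields that are generated and recorded in one small open set during a finite time. Known H\"older estimates for an unknown wave speed need geometric hypotheses on the rays and measurements of transmitted waves. We prove that neither is needed for almost every medium of high but finite smoothness. Take any such medium and add an arbitrarily small random perturbation with a power law spectrum. With probability one, the near-field operator determines the perturbed permittivity with H\"older stability, among all permittivities that obey an a priori bound. The aperture may be arbitrarily small, trapped rays and caustics are allowed, and the estimate holds on every compact subset of the region from which an echo can return in the recording time. We also show that, for an aperture on one side of the scatterer, no H\"older estimate holds uniformly over all media. The proof rests on a sampling test that decides from the data whether two rays cross.\bigskip

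\noindent\textbf{keywords}: Inverse scattering, electromagnetism, time domain, limited aperture, stability, random media

\section{Introduction}

This paper is about reconstructing the permittivity $\ep$ of a bounded penetrable scatterer from time domain electromagnetic measurements. Sources and receivers occupy an open set $U$ outside the scatterer, called the aperture, and operate for $0<t<T$. When $U$ is small, most of the energy that enters the scatterer is never recorded. We ask how accurately noisy data of this kind determine $\ep$.

At a single frequency the known stability estimates are logarithmic, even for a full aperture \cite{Caro}. Mandache \cite{Mandache} showed in the scalar case that this cannot be avoided; see \cite{KRS} for a general account of such instabilities.

Time domain data contain all frequencies, and sampling methods have been adapted to exploit them \cite{CHLM,CMS}. L\"ahivaara, Monk and Selgas \cite{LMS} brought the time domain linear sampling method to Maxwell's equations. Their analysis concerns impenetrable scatterers, and they single out penetrable scatterers and limited apertures for further study. Behind both topics lies a question that does not depend on the algorithm: can a penetrable scatterer be recovered from a small aperture with an error that is a power of the noise level?

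Two kinds of results are known. The boundary control method of Belishev \cite{Belishev}, with Tataru's unique continuation theorem \cite{Tataru}, gives uniqueness without geometric hypotheses. It was extended to Maxwell's equations with partial data in \cite{KLS}. Its quantitative versions in general geometry, proved for scalar equations, have a modulus of continuity of log-log type \cite{BKL,BILL}. H\"older estimates are obtained instead from the travel times of transmitted rays. They require simple metrics and full boundary data \cite{SU,BD}, or a strictly convex foliation and access to both ends of the rays used \cite{SUV}. See \cite{Zhai} for uniqueness for Maxwell's equations under a foliation condition, and the introduction of \cite{ORS} for further references. A small aperture far from the scatterer may receive no transmitted ray at all.

We show that the answer to the question is nevertheless positive for almost every medium. Let $K\ge100$ and let $\ep$ be the sum of an arbitrary $W^{K,\infty}$ background and an arbitrarily small random Fourier series in the same space. Theorem~\ref{th:main} states that, almost surely,
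\[
\sup_X|\ep-\tep|\le C\,\|\mathcal N_\ep-\mathcal N_{\tep}\|^{\alpha}
\]
for \emph{every} permittivity $\tep$ obeying an a priori $W^{K,\infty}$ bound. Here $\mathcal N_\ep$ is the near-field operator on $U\times(0,T)$, and $X$ is any compact set of points whose travel time to $U$ is less than $T/2$. No larger region affects the data. The exponent $\alpha>0$ does not depend on the aperture, the time or the background. The data come from one realization, and neither the background nor the perturbation is assumed known. To our knowledge this is the first H\"older estimate for the wave speed of a linear equation that needs no condition on the rays or on the size of the aperture.

The proof uses echoes in place of transmitted rays. We send a wave packet along one ray and listen along a neighbouring one. If the rays cross at the right time, the random perturbation produces a single scattering echo, whose size is almost surely at least a fixed power of the wavelength. If they miss each other, only double scattering contributes, and this is much weaker in \emph{every} $W^{K,\infty}$ medium. Thus rays that cross for $\ep$ must nearly cross for $\tep$, and this forces $\tep$ to be close to $\ep$.

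Several ingredients have antecedents. Finding a velocity from the travel times to point diffractors goes back to Dix \cite{Dix}. Uniqueness from such travel times, taken as given data, was proved by Kurylev, Lassas and Uhlmann \cite{KLU} and, for conformally Euclidean metrics and local data, by de Hoop et al.\ \cite{dH}. Our Section~\ref{sec:geom} is a quantitative argument in that spirit. The dominance of single scattering by a random field at high frequency was used in \cite{LPS} to recover statistics of a potential, and echoes from random microstructure are used in \cite{GGGM} to estimate an effective sound speed. The commutator method of Section~\ref{sec:packets} is the classical one for conormal waves, see e.g.\ \cite{MR}. The new step is to extract the crossing relation from the full wave data, with polynomial accuracy and against an arbitrary competing medium.

Section~\ref{sec:fwd} treats the forward problem and constructs the wave packets. Section~\ref{sec:inv} formulates the inverse problem, analyzes the sampling test and proves the stability theorem. Section~\ref{sec:fail} shows that there is no uniform H\"older estimate.

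Vector fields are printed in bold, and $\langle\cdot,\cdot\rangle$ is the bilinear $L^2$ pairing, without conjugation. The letters $c,C$ denote positive constants that may change from line to line and never depend on the frequency $\lambda$.

\section{Maxwell's equations in a penetrable medium}\label{sec:fwd}

The scatterer is nonmagnetic and lies in the unit ball $\Omega\subset\R^3$. The speed of light in vacuum is $1$. Fix an integer $K\ge100$. For $M\ge2$ we consider the real scalar permittivities
\[
\cK(M)=\{\ep\in W^{K,\infty}(\R^3)\;|\;\ep=1\text{ outside }\Omega,\ \ \ep\ge 1/M,\ \ \|\ep\|_{W^{K,\infty}}\le M\}.
\]
We give $\cK(M)$ the $C^{K-1}$ topology, in which it is compact.

\subsection{Time domain equations and travel times}

The electric field generated by a source $\bF$ satisfies
\[
P_\ep\bE:=\ep\,\bE_{tt}+\curl\curl\bE=\bF\qquad\text{in }\R^3\times\R .
\]
For compactly supported $\bF\in L^2$, let $S_\ep\bF$ be the solution that vanishes for large negative times. The transpose $S_\ep^t$ gives the solution that vanishes for large positive times. Both operators commute with $\partial_t$. The energy identity has two standard consequences.
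\begin{itemize}
\item[(E1)] On bounded time intervals, $S_\ep$ and $\partial_tS_\ep$ are bounded in $L^2$, uniformly for $\ep\in\cK(M)$.
\item[(E2)] If $\phi$ is Lipschitz, $|\nabla\phi|^2\le\ep$, and $\bF$ is supported in $\{t\ge\phi(x)\}$, then so is $S_\ep\bF$.
\end{itemize}
The time reversed statements hold for $S^t_\ep$. For smooth $\bF$ we also have
\begin{equation}\label{eq:res}
S_{\tep}\bF-S_\ep\bF=-S_{\tep}\,(\tep-\ep)\,\partial_t^2S_\ep\bF .
\end{equation}

Rays are the geodesics of the complete metric $g=\ep\,dx^2$. We write $d$ for its distance, the travel time, and $\exp_y$ for its exponential map. Objects that belong to $\tep$ carry a tilde. Let $\cI$ be the set of $(y,v,\ep)\in\R^3\times\R^3\times\cK(M)$ such that $t\mapsto\exp_y(tv)$ is minimizing on $[0,t_1]$ for some $t_1>1$. Equivalently, its restriction to $[0,1]$ is the only minimizer between its end points, and these are not conjugate. We use the following standard facts.
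\begin{itemize}
\item[(G1)] The set $\cI$ is open, and star-shaped in $v$. On it, $(y,v)\mapsto(y,\exp_yv)$ is a diffeomorphism for each $\ep$. This map and its inverse have uniform $C^{K-2}$ bounds on compact subsets of $\cI$.
\item[(G2)] If an initial piece is removed from a minimizing geodesic, the rest defines an element of $\cI$.
\end{itemize}
Openness with respect to $\ep$ is proved as for $(y,v)$: a second minimizer for nearby data would converge to the given geodesic, contradicting the local injectivity of the exponential map. Fact (G2) is the symmetry of the cut locus.

\subsection{Analysis of wave packets based on energy estimates}\label{sec:packets}

Let $\lambda$ be a large frequency, and define two lengths
\[
\rho=\lambda^{-1/12},\qquad h=\rho^{1/2}=\lambda^{-1/24}.
\]
Fix $a>0$ and a smooth function $\zeta\ge0$ supported in the unit ball of $\R^4$, with $\zeta(0)>0$. Given a point $y$ and unit vectors $\omega$ and $\bp$, set
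\begin{equation}\label{eq:source}
b(x,t)=\frac1\rho\,\zeta\Big(\frac{x-y-a\omega}{\rho},\frac{t-a}{\rho}\Big),\qquad
\bff=-i\lambda e^{i\lambda(|x-y|-t)}\,b\,\bp,\qquad
\bF_{y,\omega}=\lambda^{-2}\curl\curl\bff .
\end{equation}
This source does not depend on the medium, and $\|\bF_{y,\omega}\|_{H^j}\le C_j\lambda^{j+1}$ for $j\ge0$.

We call the ray $(y,\omega,\ell)$ \emph{admissible} for $\ep$ if the ball $B(y,2a)$ is disjoint from $\overline\Omega$, $\ell\ge2a$, $|\bp\times\omega|\ge1/2$, and $(y,\ell\omega,\ep)\in\cI$. We write $\gamma(t)=\exp_y(t\omega)$. All estimates for admissible rays are meant for large $\lambda$. They are uniform when $a$ and $M$ are fixed and $(y,\ell\omega,\ep)$ stays in a compact subset of $\cI$.

We need an approximate solution that is supported near the ray and whose residual is much smaller than $\lambda^{-K/2}$. Geometrical optics does not give this, because it spends two derivatives of $\ep$ for each power of $\lambda$. The following argument spends one derivative for each factor $\lambda^{-3/4}$.

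\paragraph{Reduction to a scalar principal part.}
Define
\[
\cA=\ep^{-1}\curl\curl,\qquad \cL\bZ=\bZ_{tt}+\cA\bZ-\nabla\big(\ep^{-2}\Div(\ep\bZ)\big).
\]
The principal part of $\cL$ is $\partial_t^2-\ep^{-1}\Delta$. Since $\curl\nabla=0$,
\begin{equation}\label{eq:inter}
P_\ep\,\cA=\curl\curl\,\cL .
\end{equation}
Near the ray we use geodesic polar coordinates $x=\exp_y(r\,\omega(z))$, where $z\in\R^2$ parametrizes the unit sphere near $\omega=\omega(0)$. They are valid for $a/2\le r\le\ell+c$ and $|z|\le c$, and there $r=d(x,y)$. On the support of $\bff$ we have $r=|x-y|$. Vector fields keep their Cartesian components. By the Gauss lemma,
\[
\cL=\partial_t^2-\partial_r^2-H^{jk}\partial_{z_j}\partial_{z_k}+B\partial_r+B^j\partial_{z_j}+B^0 .
\]
Here $(H^{jk})$ is positive definite and $B,B^j,B^0$ are real $3\times3$ matrices. The coefficients do not depend on $t$ and are bounded in $C^n$, where $n=K-4$. After shrinking the coordinate patch we extend them to all $(r,z)\in\R^3$, keeping these properties. Let $\bZ$ be the causal solution of the extended system $\cL\bZ=\bff$. Norms below are taken over $\R^3\times(0,\ell+1)$.

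\paragraph{Tangential regularity.}
Consider the commuting operators
\[
Y_0=\partial_t+i\lambda,\qquad Y=(Y_1,Y_2,Y_3)=(\partial_t+\partial_r,\ \partial_{z_1},\ \partial_{z_2}),
\]
and put $\bZ_{\beta,l}=(\rho Y)^\beta(\rho Y_0)^l\bZ$. On a product $e^{i\lambda(r-t)}\bA$ these operators differentiate only $\bA$. Hence $\|(\rho Y)^\beta(\rho Y_0)^l\bff\|_{L^2}\le C\lambda$.

The operator $Y_0$ commutes with $\cL$. The only second order terms of $\cL$ with variable coefficients are products of $Y_2$ and $Y_3$. Therefore, for $|\beta|\le n$,
\begin{equation}\label{eq:comm}
[\cL,(\rho Y)^\beta]=\sum_{|\beta'|\le|\beta|}Q_{\beta\beta'}\,(\rho Y)^{\beta'},
\end{equation}
where the $Q_{\beta\beta'}$ are first order operators with uniformly bounded coefficients. The energy inequality and Gronwall's lemma give
\begin{equation}\label{eq:N0}
\sum_{|\beta|,\,l\le n}\|\bZ_{\beta,l}\|_{H^1}\le C\sum_{|\beta|,\,l\le n}\|(\rho Y)^\beta(\rho Y_0)^l\bff\|_{L^2}\le C\lambda .
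\end{equation}
The identity $i\lambda=Y_0-\partial_t$ yields the pointwise bound
\begin{equation}\label{eq:gain}
|\bZ_{\beta,l}|\le(\lambda\rho)^{-1}\big(|\bZ_{\beta,l+1}|+|\partial_t\bZ_{\beta,l}|\big).
\end{equation}

\paragraph{Decay away from the ray.}
Put $s=t-r$, and choose $C_0$ so that $|(s,z)|\le C_0\rho$ on $\supp\bff$. Let $\chi_0=1$. For $1\le j\le n$, let $\chi_j$ be a smooth function of $(s,z)/\rho$ that vanishes for $|(s,z)|\le(C_0+2j)\rho$ and equals $1$ for $|(s,z)|\ge(C_0+2j+1)\rho$. Since $[\partial_t^2-\partial_r^2,\chi_j]=2(\partial_s\chi_j)Y_1$, every field $\bv$ satisfies
\begin{equation}\label{eq:cut}
|[\cL,\chi_j]\bv|\le C\rho^{-2}\big(|\bv|+|\rho Y\bv|\big).
\end{equation}
Define
\[
N_j=\sum_{|\beta|,\,l\le n-j}\|\chi_j\bZ_{\beta,l}\|_{H^1}.
\]
For $j\ge1$ we have $\chi_j\bff=0$. We apply the energy inequality to the fields $\chi_j\bZ_{\beta,l}$, using \eqref{eq:comm}, \eqref{eq:cut} and $[Q_{\beta\beta'},\chi_j]=O(\rho^{-1})$. We then use \eqref{eq:gain} and the fact that $\chi_{j-1}=1$ near $\supp\chi_j$. The result is
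\[
N_j\le C\rho^{-2}\sum_{|\beta|\le n-j+1,\ l\le n-j}\|\bZ_{\beta,l}\|_{L^2(\supp\chi_j)}
\le C\lambda^{-1}\rho^{-3}N_{j-1}=C\lambda^{-3/4}N_{j-1}.
\]
Together with \eqref{eq:N0}, this gives $N_{n-3}\le C\lambda^{1-3(K-7)/4}\le C\lambda^{7-3K/4}$.

Let $\chi=1-\chi_n$. For $t\le\ell+4h$ the field $\chi\bZ$ is supported inside the coordinate patch, so it is a field on physical space. We set
\[
\bu=\lambda^{-2}\cA(\chi\bZ),\qquad \bR=\lambda^{-2}\curl\curl\big([\cL,\chi]\bZ\big).
\]
By \eqref{eq:inter}, $P_\ep\bu=\bF_{y,\omega}+\bR$. The residual $\bR$ involves at most three derivatives of $\bZ$, with coefficients $O(\lambda^{-2}\rho^{-4})$, on a set where $\chi_{n-3}=1$. Since $\partial_t=Y_0-i\lambda$ and $\partial_r=Y_1-Y_0+i\lambda$, we obtain
\[
\|\bR\|_{L^2}\le C\lambda\rho^{-4}N_{n-3}\le C\lambda^{9-3K/4}.
\]

\paragraph{The leading term.}
Write $\bZ=e^{i\lambda(r-t)}\bA$, and note that
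\begin{equation}\label{eq:conj}
e^{-i\lambda(r-t)}\,\cL\,e^{i\lambda(r-t)}=-i\lambda(2Y_1-B)+\cL .
\end{equation}
Let $\bA_0$ be the causal solution of $(2Y_1-B)\bA_0=b\,\bp$. It is supported in $|(s,z)|\le C_0\rho$, and its derivatives of order $j\le n$ are $O(\rho^{-j})$. The field $e^{i\lambda(r-t)}(\bA-\bA_0)$ solves the extended system with source $-e^{i\lambda(r-t)}\cL\bA_0$. We apply to it the first inequality in \eqref{eq:N0}, with $7$ in place of $n$, and then \eqref{eq:gain}. This gives $\|(\rho\partial)^\beta(\bA-\bA_0)\|_{L^2}\le C\lambda^{-1}\rho^{-3/2}$ for all space-time derivatives of order $|\beta|\le6$. Sobolev's inequality at scale $\rho$ then shows that
\[
|(\rho\partial)^\beta(\bA-\bA_0)|\le C\lambda^{-1}\rho^{-7/2}\le C\rho\qquad\text{for }|\beta|\le3 .
\]
Hence $\bu_t=-i\lambda e^{i\lambda(r-t)}(\Pi\bA_0+O(\rho))$, where $\Pi$ is the orthogonal projection onto the plane perpendicular to $\nabla r$.

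Let $\Theta$ be the fundamental matrix of $2\partial_r-B$ along $z=0$, from $r=a$ to $r=\ell$. Let $\vartheta\ge0$ be the causal solution of $2Y_1\vartheta=b$. Within distance $O(\rho)$ of $(\gamma(\ell),\ell)$ we have $\Pi\bA_0=\vartheta\,\bq+O(\rho)$, where $\bq=\Pi\Theta\bp$ with $\Pi$ evaluated at $\gamma(\ell)$.

To bound $\bq$ from below, insert $\varphi=e^{i\lambda(r-t)}$ in the identity $\cL\nabla\varphi=\nabla(\varphi_{tt}-\ep^{-2}\Div(\ep\nabla\varphi))$. By \eqref{eq:conj}, the coefficients of $\lambda^2$ give
\[
(2Y_1-B)\nabla r=\ep^{-2}\Div(\ep\nabla r)\,\nabla r .
\]
So $\Theta$ maps $\R\omega$ onto $\R\dot\gamma(\ell)$. Since $\Theta^{-1}$ is bounded, $|\bq|\ge c\,|\bp\times\omega|$. We collect these facts in a lemma.

\begin{lemma}\label{lem:packet}
Let $(y,\omega,\ell)$ be admissible for $\ep$. There are fields $\bu$ and $\bR$, defined for $t\le\ell+4h$, such that $P_\ep\bu=\bF_{y,\omega}+\bR$ and the following hold.
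\begin{itemize}
\item[(i)] The fields $\bu$, $\bR$ and $\bF_{y,\omega}$ are supported in the tube
$\cT=\{a-\rho\le t\le\ell+4h,\ |x-\gamma(t)|\le C\rho\}$.
\item[(ii)] $\|\bR\|_{L^2}\le C\lambda^{9-3K/4}$.
\item[(iii)] Within distance $O(\rho)$ of $(\gamma(\ell),\ell)$,
\[
\bu_t=-i\lambda\,e^{i\lambda(d(x,y)-t)}\big(\vartheta(x,t)\,\bq+O(\rho)\big).
\]
Here $0\le\vartheta\le C$, and $\vartheta\ge c$ within distance $c\rho$ of $(\gamma(\ell),\ell)$. The vector $\bq$ is real, satisfies $|\bq|\ge c$, and is a Lipschitz function of $(y,\omega,\ell)$.
\end{itemize}
\end{lemma}

\section{The inverse problem and a sampling test for crossing rays}\label{sec:inv}

Let $U\subset\R^3\setminus\overline\Omega$ be a nonempty open set and let $T>0$. The data are given by the \emph{near-field operator}
\[
\mathcal N_\ep\bF=(S_\ep\bF)|_{U\times(0,T)},\qquad\bF\in C_0^\infty(U\times(0,T))^3 .
\]
We fix $p\ge0$ and measure errors in the operator norm from $H^p_0$ to $H^{-p}$:
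\[
\delta(\ep,\tep)=\sup\big\{|\langle\bG,(\mathcal N_\ep-\mathcal N_{\tep})\bF\rangle|\;\big|\;\bF,\bG\in C_0^\infty(U\times(0,T))^3,\ \|\bF\|_{H^p},\|\bG\|_{H^p}\le1\big\}.
\]
A larger $p$ gives a weaker norm.

We next specify the meaning of ``almost every medium''. Let $\ep_{\rm b}$ be any background permittivity in one of the classes $\cK(M)$. Let $\xi_m$, $m\in\mathbb Z^3$, be independent and uniformly distributed in $[-1,1]$. Set
\begin{equation}\label{eq:random}
\ep_\xi(x)=\ep_{\rm b}(x)+w(x)\sum_{m\in\mathbb Z^3}\sigma_m\,\xi_m\,(\cos m\cdot x+\sin m\cdot x),
\end{equation}
where
\[
w(x)=(1-|x|^2)_+^K,\qquad\sigma_m=\sigma(1+|m|)^{-K-4}.
\]
The strength $\sigma>0$ is any number with $2\sum\sigma_m<\min\ep_{\rm b}$. The series converges in $W^{K,\infty}$, and all realizations lie in $\cK(M)$ once $M$ is large enough, as we assume from now on.

A \emph{probe} is a list $\mathfrak c=(y,\omega,y',\omega',t_*,\bp)$. It consists of two starting points and directions, a delay and a polarization. With the sources \eqref{eq:source} we put
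\[
\bF=\bF_{y,\omega},\qquad\bG(x,t)=\bF_{y',\omega'}(x,t_*-t),\qquad D_\ep(\mathfrak c)=\langle\bG,S_\ep\bF\rangle .
\]
The number $D_\ep(\mathfrak c)$ is our indicator. If $\bF$ and $\bG$ are supported in $U\times(0,T)$, it is computed from the data and
\begin{equation}\label{eq:data}
|D_\ep(\mathfrak c)-D_{\tep}(\mathfrak c)|\le C\lambda^{2p+2}\,\delta(\ep,\tep).
\end{equation}
A probe with a splitting $t_*=\ell+\ell'$ is called \emph{narrow} for $\ep$ if both $(y,\omega,\ell)$ and $(y',\omega',\ell')$ are admissible for $\ep$ and
\begin{equation}\label{eq:narrow}
|y-y'|\le2h,\qquad|\ell-\ell'|\le2h,\qquad|\omega-\omega'|\le Ch .
\end{equation}
We denote its rays by $\gamma$ and $\gamma'$. A prime always refers to the second ray, and a dot denotes a derivative.

\subsection{Analysis of the indicator for rays that miss each other}

The first estimate is deterministic and holds for every medium.

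\begin{lemma}\label{lem:miss}
There is $C_1$ with the following property. If $\mathfrak c$ is narrow for $\ep\in\cK(M)$ and
\begin{equation}\label{eq:miss}
|\gamma(\ell+s)-\gamma'(\ell'-s)|>C_1\rho\qquad\text{for all }|s|\le4h,
\end{equation}
then $|D_\ep(\mathfrak c)|\le C\lambda^{-13K/10}$.
\end{lemma}

\begin{proof}
Multiply the packet of Lemma~\ref{lem:packet} by a smooth function of $t$ with values in $[0,1]$, equal to $1$ for $t\le\ell+3h$ and to $0$ for $t\ge\ell+4h$. The resulting field $\bu$ satisfies
\[
P_\ep\bu=\bF+\bR+\bJ .
\]
All terms are supported in $\cT$, the residual $\bR$ still satisfies (ii), and $\bJ$ is supported in $\{t\ge\ell+3h\}$. Do the same for the second ray and replace $t$ by $t_*-t$. This gives a field $\bv$ with $P_\ep\bv=\bG+\bR'+\bJ'$, all terms being supported in the time reversed tube $\cT'$. From $S_\ep\bF=\bu-S_\ep(\bR+\bJ)$ and $S_\ep^t\bG=\bv-S_\ep^t(\bR'+\bJ')$ we get
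\[
D_\ep(\mathfrak c)=\langle\bG,\bu\rangle-\langle\bv,\bR+\bJ\rangle+\langle\bR'+\bJ',S_\ep(\bR+\bJ)\rangle .
\]
The tubes $\cT$ and $\cT'$ share only the times $|t-\ell|\le4h$. If $C_1$ is large, \eqref{eq:miss} makes them disjoint, and the first two terms vanish.

Both rays are minimizing. Hence $t+d(x,y')\le t_*+C\rho$ on $\cT'$. On $\supp\bJ$, \eqref{eq:narrow} gives
\[
t+d(x,y')\ge t+d(x,y)-2h\ge2t-2h-C\rho\ge2\ell+4h-C\rho\ge t_*+2h-C\rho .
\]
By (E2), the bound $t+d(x,y')\ge t_*+2h-C\rho$ also holds on $\supp S_\ep\bJ$. Since $\rho=h^2$, the field $S_\ep\bJ$ vanishes on $\cT'$. By symmetry, $S_\ep^t\bJ'$ vanishes on $\cT$. Thus $D_\ep(\mathfrak c)=\langle\bR',S_\ep\bR\rangle=O(\lambda^{18-3K/2})$, and the claim follows because $K\ge100$.
\end{proof}

\subsection{Analysis of the indicator for rays that cross}

We write $D(\mathfrak c,\xi)$ for the indicator of $\ep_\xi$, and $\partial_m=\partial/\partial\xi_m$. We say that a narrow probe \emph{crosses} if there is a point $x_1$ with
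\begin{equation}\label{eq:cross}
|x_1|\le1-h,\qquad|\gamma(\ell)-x_1|+|\gamma'(\ell')-x_1|\le C\rho^2 .
\end{equation}

\begin{lemma}\label{lem:hit}
If $\mathfrak c$ is narrow for $\ep_\xi$ and crosses, there is $m$ with $\lambda^{9/10}\le|m|\le\lambda^{4/3}$ such that
\[
|\partial_mD(\mathfrak c,\xi)|\ge\tau:=\lambda^{-5-25K/24}.
\]
\end{lemma}

\begin{proof}
Let $\bE=S_{\ep_\xi}\bF$ and $\bE'=S^t_{\ep_\xi}\bG$. By \eqref{eq:res} and an integration by parts in time,
\begin{equation}\label{eq:dD}
\partial_mD=\sigma_m\int_\Omega Q(x)\,(\cos m\cdot x+\sin m\cdot x)\,dx,\qquad Q(x)=w(x)\int_\R\bE_t\cdot\bE'_t\,dt .
\end{equation}
By (E1), $\|Q\|_{L^1}\le C\lambda^2$. Put $\Phi(x)=d(x,y)+d(x,y')-t_*$ and $\eta=\nabla\Phi(x_1)$. The two rays are nearly parallel, so $c\le|\eta|\le C$. We test $Q$ against
\[
\psi(x)=e^{-i\lambda(\Phi(x_1)+\eta\cdot(x-x_1))}\,\zeta\big(\lambda^{2/3}(x-x_1),0\big).
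\]

By (E2), $\bE$ is supported in $\{t\ge d(x,y)-C\rho\}$ and $\bE'$ in $\{t\le t_*-d(x,y')+C\rho\}$. For $x\in\supp\psi$, therefore, only the times $|t-\ell|\le C\rho$ contribute to $Q(x)$. At these times we replace $\bE_t$ and $\bE'_t$ by the time derivatives of the two packets. By (E1) and Lemma~\ref{lem:packet}(ii), this changes $\int Q\psi$ by $O(\lambda^{10-3K/4})$. By Lemma~\ref{lem:packet}(iii), the product of the two derivatives is
\[
\lambda^2e^{i\lambda\Phi(x)}\big(\vartheta(x,t)\,\vartheta'(x,t_*-t)\,\bq\cdot\bq'+O(\rho)\big).
\]
Since $\bq'=\bq+O(h)$ and both vectors are real, $\bq\cdot\bq'\ge c$. On $\supp\psi$, condition \eqref{eq:cross} gives $w\ge ch^K$ and $\int\vartheta\vartheta'\,dt\ge c\rho$. Also, the phase of $e^{i\lambda\Phi}\psi$ is $O(\lambda^{-1/3})$ there. It follows that
\[
\mathrm{Re}\int Q\psi\,dx\ge c\,\rho h^K-C\lambda^{10-3K/4}\ge c\,\lambda^{-1/12-K/24}.
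\]

Expand $\psi$ in a Fourier series on $(-\pi,\pi)^3$. The coefficients have bounded $\ell^1$ norm, and those with $|m+\lambda\eta|>\lambda^{3/4}$ contribute $O(\lambda^{-j})$ to this norm for every $j$. Hence $|\int Qe^{im\cdot x}dx|\ge c\lambda^{-1/12-K/24}$ for some $m$ with $c\lambda\le|m|\le C\lambda$. The function $e^{im\cdot x}$ is a fixed linear combination of the modes $m$ and $-m$ in \eqref{eq:dD}, and $\sigma_m\ge c\lambda^{-K-4}$. So the claim holds for $m$ or for $-m$.
\end{proof}

We now choose a deterministic family of probes. For $j\in\mathbb N$ take $a=1/j$. For each $\lambda\in\{2,4,8,\dots\}$, choose a finite set $\mathcal P_{j,\lambda}$ that is $\rho^2$-dense among the probes with $|y|,|y'|,|t_*|\le j$ and $\bp\in\{\mathbf e_1,\mathbf e_2,\mathbf e_3\}$. There are eleven continuous parameters, so $C_j\rho^{-22}\le C_j\lambda^2$ probes suffice.

\begin{proposition}\label{prop:as}
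Almost surely, the following holds for every $j$ and all sufficiently large dyadic $\lambda$. If $\mathfrak c\in\mathcal P_{j,\lambda}$ is narrow for $\ep_\xi$ and crosses, then
\[
|D(\mathfrak c,\xi)|\ge\lambda^{-5K/4}.
\]
\end{proposition}

\begin{remark}
The threshold for $\lambda$ depends on $\xi$, on $j$, on the compact subset of $\cI$ that contains the rays, and on the constants in \eqref{eq:narrow} and \eqref{eq:cross}. The exceptional null set does not depend on these choices. Since $5/4<13/10$, Lemma~\ref{lem:miss} and Proposition~\ref{prop:as} together show that the size of the indicator separates crossing rays from rays that miss each other.
\end{remark}

\begin{proof}
Fix $j$. For any $\mathfrak c\in\mathcal P_{j,\lambda}$ and $\lambda^{9/10}\le|m|\le\lambda^{4/3}$, consider the event
\[
\mathcal B(\mathfrak c,m)=\{\xi\;|\;|\partial_mD(\mathfrak c,\xi)|\ge\tau\ \text{ and }\ |D(\mathfrak c,\xi)|\le\lambda^{-7}\tau\}.
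\]
Its definition does not refer to rays. Applying \eqref{eq:res} twice and using (E1), we find that for all $\xi$ and large $\lambda$
\[
|\partial_m^2D|\le C_j\sigma_m^2\|\bF\|_{H^4}\|\bG\|_{L^2}\le C_j\lambda^{6-9(K+4)/5}\le\tau/4 .
\]
Freeze all variables except $\xi_m$, and regard $D$ as a function on $[-1,1]$. If the corresponding section of $\mathcal B(\mathfrak c,m)$ is not empty, then $\partial_mD$ stays within $\tau/2$ of a fixed number of modulus at least $\tau$. Thus $|D(s)-D(s')|\ge\tau|s-s'|/2$, and the section has diameter at most $4\lambda^{-7}$. By Fubini's theorem, $\mathcal B(\mathfrak c,m)$ has probability at most $2\lambda^{-7}$.

There are at most $C_j\lambda^6$ pairs $(\mathfrak c,m)$, and $\lambda^{-1}$ is summable over dyadic $\lambda$. By the Borel--Cantelli lemma, almost surely none of these events occurs once $\lambda$ is large, and this holds for every $j$. For such $\xi$ and $\lambda$, Lemma~\ref{lem:hit} gives $|D|>\lambda^{-7}\tau\ge\lambda^{-5K/4}$ for each narrow probe in $\mathcal P_{j,\lambda}$ that crosses.
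\end{proof}

\subsection{From crossing rays to the permittivity}\label{sec:geom}

In this subsection $\ep=\ep_\xi$ is a fixed realization for which Proposition~\ref{prop:as} holds, and
\begin{equation}\label{eq:alpha}
\alpha=\frac1{96(K+p)} .
\end{equation}

\begin{proposition}\label{prop:local}
Let $\ep_*\in\cK(M)$, $y_0\in U$ and $2|v_0|<T$. Suppose that $(y_0,v_0,\ep)$ and $(y_0,v_0,\ep_*)$ belong to $\cI$, and that $x_0=\exp_{y_0}v_0\in\overline\Omega$. Then there is $C$ such that
\[
|\ep(x)-\tep(x)|\le C\,\delta(\ep,\tep)^\alpha
\]
for all $(x,\tep)$ in a neighbourhood of $(x_0,\ep_*)$ in $\R^3\times\cK(M)$.
\end{proposition}

\begin{proof}
It suffices to show, for all sufficiently large dyadic $\lambda$, that
\begin{equation}\label{eq:goal}
\delta(\ep,\tep)\le\lambda^{-2(K+p)}\quad\Longrightarrow\quad|\ep(x)-\tep(x)|\le Ch^{1/2}=C\lambda^{-1/48}.
\end{equation}
Indeed, for small $\delta>0$ we take the largest dyadic $\lambda$ allowed. For $\delta=0$ we let $\lambda\to\infty$. For $\delta$ bounded away from zero the estimate is trivial.

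Let $\gamma_0$ be the segment $\exp_{y_0}([0,1]v_0)$. By (G1), we can choose a neighbourhood $\cO$ of $\gamma_0$, a ball $V$ centred at $y_0$ and a neighbourhood of $\ep_*$ with the following property. For $x\in\cO$, $y\in V$ and $\tep$ in that neighbourhood, the triples $(y,\exp_y^{-1}x,\ep)$ and $(y,\exp_y^{-1}x,\tep)$ stay in a compact subset of $\cI$, and $2d(x,y)\le T-c$. We also fix $j\ge T+|y_0|+1$ and $a=1/j$, and shrink $V$ and enlarge $j$ so that $B(y,3a)\subset U$ for all $y\in V$. Define
\[
\Psi_y(x)=\widetilde{\exp}_y\big(\exp_y^{-1}x\big).
\]
These maps have uniform $C^{K-2}$ bounds in $(x,y)$, and their Jacobians in $x$ have uniformly bounded inverses. They satisfy
\begin{equation}\label{eq:dist}
\tilde d(\Psi_y(x),y)=d(x,y).
\end{equation}
Below we shrink the neighbourhoods finitely many times, independently of $\lambda$.

\medskip\noindent\emph{Step 1. The map $\Psi_y$ is almost independent of $y$.}
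Let $x\in\cO$ with $|x|\le1-h$. Let $e$ be a unit vector and suppose that $y$ and $y'=y+he$ lie in $V$. Write
\[
\exp_y^{-1}x=\ell\omega,\qquad\exp_{y'}^{-1}x=\ell'\omega',\qquad t_*=\ell+\ell' .
\]
Then $|\ell-\ell'|\le h$ and $|\omega-\omega'|\le Ch$. Choose a coordinate vector $\bp$ with $|\bp\times\omega|^2\ge2/3$, and then a probe $\mathfrak c\in\mathcal P_{j,\lambda}$ within $\rho^2$ of $(y,\omega,y',\omega',t_*,\bp)$. Split its delay so that the first length is $\ell$. This probe is narrow for both media and crosses for $\ep$. Its source and receiver are supported in $U\times(0,T)$. By Proposition~\ref{prop:as}, \eqref{eq:data} and the hypothesis in \eqref{eq:goal},
\[
|D_{\tep}(\mathfrak c)|\ge\lambda^{-5K/4}-C\lambda^{2-2K}\ge\tfrac12\lambda^{-5K/4}.
\]
By Lemma~\ref{lem:miss}, condition \eqref{eq:miss} must fail for $\tep$. Let $\tilde\gamma$ and $\tilde\gamma'$ be the rays of $\tep$ issued from $(y,\omega)$ and $(y',\omega')$. They differ from the rays of $\mathfrak c$ by $O(\rho^2)$. So there is $|s|\le4h$ with
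\[
|\tilde\gamma(\ell+s)-\tilde\gamma'(\ell'-s)|\le C\rho=Ch^2 .
\]
Now $\tilde\gamma(\ell)=\Psi_y(x)$ and $\tilde\gamma'(\ell')=\Psi_{y'}(x)$, and the velocities at these points differ by $O(h)$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
h\,(e\cdot\nabla_y)\Psi_y(x)-2s\,\dot{\tilde\gamma}(\ell)=O(h^2).
\end{equation}

Next differentiate \eqref{eq:dist} in $y$. The gradients of $\tilde d$ and $d$ in their second arguments both equal $-\omega$, so they cancel. The gradient of $\tilde d$ in its first argument is parallel to $\dot{\tilde\gamma}(\ell)$. Hence the two vectors on the left of \eqref{eq:taylor} are orthogonal, and $|\nabla_y\Psi_y(x)|\le Ch$.

By Lipschitz continuity in $x$, this bound extends to $x\in\cO\cap\overline\Omega$ after shrinking $\cO$ and $V$. Put $\Psi=\Psi_{y_0}$. Integrating in $y$ and using \eqref{eq:dist}, we obtain
\begin{equation}\label{eq:ey}
e_y(x):=\tilde d(\Psi(x),y)-d(x,y)=O(h)\qquad\text{for }x\in\cO\cap\overline\Omega,\ y\in V .
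\end{equation}

\medskip\noindent\emph{Step 2. The map $\Psi$ is almost an isometry.}
Let $x_1\in\gamma_0\cap\overline\Omega$ and let $B_1$ be a small ball centred at $x_1$. For small $V$, (G1) bounds $e_y$ in $C^6(B_1)$. Interpolation with \eqref{eq:ey} on the convex set $B_1\cap\Omega$ gives $\|e_y\|_{C^3(B_1\cap\overline\Omega)}\le Ch^{1/2}$.

The function $d_y=d(\cdot,y)$ solves the eikonal equation for $g$. The function $d_y+e_y$ solves it for $\hat g=\Psi^*\tilde g$. Subtracting the two equations gives
\[
(\hat g^{ik}-g^{ik})\,\partial_id_y\,\partial_kd_y=O(h^{1/2})\qquad\text{in }C^2(B_1\cap\overline\Omega).
\]
The points $x_1$ and $y_0$ are not conjugate. So the directions of $\nabla d_y(x_1)$, $y\in V$, fill an open subset of the sphere. We can therefore fix six points $y\in V$ for which the matrices $\nabla d_y\otimes\nabla d_y$ form a basis of the symmetric matrices on $\overline{B_1}$, after shrinking $B_1$. Solving this linear system yields
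\begin{equation}\label{eq:iso}
\|\hat g-g\|_{C^2(B_1\cap\overline\Omega)}\le Ch^{1/2}.
\end{equation}
Finitely many such balls cover $\gamma_0\cap\overline\Omega$.

\medskip\noindent\emph{Step 3. The map $\Psi$ is almost the identity.}
There is nothing to prove for $x\notin\Omega$. Let $x\in\Omega$ be near $x_0$, and let $\gamma$ be the minimizing ray of $\ep$ from $y_0$ to $x$. It is straight until it first meets $\overline\Omega$. Near each earlier point, $\Psi$ is the identity and $\hat g=g$. Afterwards $\gamma$ stays in $\overline\Omega$ by convexity, and lies in the balls of Step 2. So at every point of $\gamma$, the tensor $\hat g-g$ and its derivatives of order at most two are $O(h^{1/2})$.

We finish with a quantitative form of Liouville's theorem on conformal maps. Put $\kappa=(\tep\circ\Psi/\ep)^{1/2}$. The flat metric $\Psi^*dx^2=\hat g/(\tep\circ\Psi)$ differs from $\kappa^{-2}dx^2$ by $O(h^{1/2})$ along $\gamma$, with two derivatives. Hence, along $\gamma$,
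\[
\mathrm{Ric}(\kappa^{-2}dx^2)=\kappa^{-1}\nabla^2\kappa+\big(\kappa^{-1}\Delta\kappa-2\kappa^{-2}|\nabla\kappa|^2\big)I=O(h^{1/2}).
\]
We take the trace to eliminate $\Delta\kappa$. Since $\nabla\kappa$ is bounded, this gives $|\nabla^2\kappa|\le C(|\nabla\kappa|+h^{1/2})$. Near $y_0$ we have $\kappa=1$, so Gronwall's lemma shows that
\[
|\kappa-1|+|\nabla\kappa|\le Ch^{1/2}\qquad\text{along }\gamma .
\]
Thus the Christoffel symbols $\Gamma^l_{ik}$ of $\Psi^*dx^2$ are $O(h^{1/2})$ along $\gamma$. Since $\partial_i\partial_k\Psi=\Gamma^l_{ik}\partial_l\Psi$, two integrations along $\gamma$ give $|\Psi(x)-x|\le Ch^{1/2}$. Finally,
\[
|\tep(x)-\ep(x)|\le C|\Psi(x)-x|+\ep(x)\,|\kappa(x)^2-1|\le Ch^{1/2},
\]
which proves \eqref{eq:goal}.
\end{proof}

\subsection{Stability of the inverse problem}

We can now state and prove our main result.

\begin{theorem}\label{th:main}
Let $K\ge100$ and let $\ep=\ep_\xi$ be given by \eqref{eq:random}. With probability one, the following holds. Let $U\subset\R^3\setminus\overline\Omega$ be any nonempty open set, let $T>0$, $p\ge0$ and $M\ge2$, and let $X$ be a compact subset of
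\[
X_T=\{x\in\R^3\;|\;2\,d(x,U)<T\}.
\]
Then there is $C$ such that
\[
\sup_X|\ep-\tep|\le C\,\delta(\ep,\tep)^{\alpha}\qquad\text{for all }\tep\in\cK(M),\qquad\alpha=\frac1{96(K+p)} .
\]
In particular, if $T>2\max_{x\in\overline\Omega}d(x,U)$, then $\|\ep-\tep\|_{L^\infty(\R^3)}\le C\,\delta(\ep,\tep)^\alpha$.
\end{theorem}

\begin{remark}
The region $X_T$ is optimal: if $\tep=\ep$ on $X_T$, then \eqref{eq:res} and (E2) give $\delta(\ep,\tep)=0$. If the near-field operator is measured with error $\nu$, the theorem shows that any member of $\cK(M)$ that fits the measurements within $\nu$ is accurate to $O(\nu^\alpha)$ on $X$.
\end{remark}

\begin{proof}
Fix a realization for which Proposition~\ref{prop:as} holds, and enlarge $M$ so that $\ep\in\cK(M)$.

We start with an observation. Let $y_1\in U$ and $x_0\in\overline\Omega$ satisfy $t_0=d(x_0,y_1)<T/2$. Suppose that $\ep_*\in\cK(M)$ equals $\ep$ on the ball $\{d(\cdot,y_1)<t_0\}$. A minimizing ray of $\ep$ from $y_1$ to $x_0$ is then also minimizing for $\ep_*$, because in either medium a path from $y_1$ needs time at least $t_0$ to leave that ball. Choose a point $y_0\in U$, $y_0\neq y_1$, on this ray. By (G2), the part from $y_0$ to $x_0$ defines an element of $\cI$ for both media. So Proposition~\ref{prop:local} applies at $(x_0,\ep_*)$.

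\medskip\noindent\emph{Uniqueness.}
Suppose that $\ep_*\in\cK(M)$ and $\delta(\ep,\ep_*)=0$. Fix $y_1\in U$, and let $t_0>0$ be the largest $t\le T/2$ such that $\ep_*=\ep$ on $\{d(\cdot,y_1)<t\}$. Assume that $t_0<T/2$, and let $d(x_0,y_1)=t_0$. If $x_0\in\overline\Omega$, the observation and Proposition~\ref{prop:local}, with $\tep=\ep_*$, show that $\ep_*=\ep$ near $x_0$. If $x_0\notin\overline\Omega$, both media equal $1$ near $x_0$. The set of such points $x_0$ is compact, so $t_0$ is not maximal. This contradiction proves that $\ep_*=\ep$ on $X_T$.

\medskip\noindent\emph{Stability.}
If the estimate fails, there are $\tep_i\in\cK(M)$ and $x_i\in X\cap\Omega$ with
\begin{equation}\label{eq:contra}
|\ep(x_i)-\tep_i(x_i)|>i\,\delta(\ep,\tep_i)^\alpha,\qquad i=1,2,\dots
\end{equation}
Then $\delta(\ep,\tep_i)\to0$. Along a subsequence, $\tep_i\to\ep_*$ in $\cK(M)$ and $x_i\to x_0\in X\cap\overline\Omega$. By \eqref{eq:res}, $\langle\bG,S_{\tep_i}\bF\rangle\to\langle\bG,S_{\ep_*}\bF\rangle$ for all test fields. Hence $\delta(\ep,\ep_*)=0$, and so $\ep_*=\ep$ on $X_T$. Choose $y_1\in U$ with $2d(x_0,y_1)<T$. By the observation, Proposition~\ref{prop:local} applies at $(x_0,\ep_*)$. This contradicts \eqref{eq:contra} for large $i$.
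\end{proof}

\begin{remark}
The theorem also holds for the acoustic equation $\ep u_{tt}-\Delta u=F$. In Section~\ref{sec:packets} one takes $\cL=\partial_t^2-\ep^{-1}\Delta$, $F_{y,\omega}=f$ and $u=\chi Z$, and omits the polarization and the projection $\Pi$. The rest of the proof is unchanged.
\end{remark}

\section{Failure of a uniform estimate}\label{sec:fail}

The constant in Theorem~\ref{th:main} depends on the true medium. We now show that, for a one-sided aperture, no H\"older estimate holds uniformly over all pairs of media, however long one records.

\begin{theorem}\label{th:fail}
Let $U\subset\{x_3<-1\}$ be bounded, and let $T>0$ and $p\ge0$. For each $\mu\ge2$ there are $\ep_\mu^\pm\in\cK(2)$ such that
\[
|\ep^+_\mu(0)-\ep^-_\mu(0)|\ge c\,\mu^{-K}\qquad\text{and}\qquad\delta(\ep_\mu^+,\ep_\mu^-)\le C_j\,\mu^{-j}\quad\text{for every }j .
\]
\end{theorem}

\begin{proof}
In this proof $x_1,x_2,x_3$ are Cartesian coordinates. Take a small real function $\varphi\in C_0^\infty(B(0,1/2))$ with $\varphi(0)\ne0$, and set
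\[
q_\theta(x)=\mu^{-K}\varphi(x)\cos(\mu x_1+\theta),\qquad\ep_\mu^+=1+q_0,\qquad\ep_\mu^-=1+q_\pi .
\]
We pass to the Fourier--Laplace domain on the line $k=\nu+i$, $\nu\in\R$. By self-adjointness, the resolvent $\mathcal R_\theta=(\curl\curl-k^2(1+q_\theta))^{-1}$ has $L^2$ norm at most $C/|k|$. Let $\mathcal R$ be the free resolvent, and let $\chi\in C_0^\infty(B(0,3/4))$ equal $1$ on $\supp\varphi$. For unit vectors $\bF,\bG\in L^2(U)^3$, put $\bu=\chi\mathcal R\bF$ and $\bv=\chi\mathcal R\bG$. The resolvent identity gives
\[
I(\theta):=\langle\bG,(\mathcal R_\theta-\mathcal R)\bF\rangle=\langle\bv,W_\theta\bu\rangle,\qquad W_\theta=k^2q_\theta+k^4q_\theta\mathcal R_\theta q_\theta .
\]
On $\supp\chi\times U$ the kernel of $\mathcal R$ is $e^{i\nu|x-y|}$ times an amplitude whose derivatives are bounded uniformly in $\nu$.

Let $\mathfrak d$ be either of the derivations $\mathfrak d_1=[\partial_1,\cdot\,]-\mu\partial_\theta$ and $\mathfrak d_3=[\partial_3,\cdot\,]$. Then $\mathfrak d^jq_\theta=O(\mu^{-K})$ for all $j$, and $\mathfrak d\mathcal R_\theta=k^2\mathcal R_\theta(\mathfrak dq_\theta)\mathcal R_\theta$. Hence
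\begin{equation}\label{eq:deriv}
\|\mathfrak d^jW_\theta\|\le C_j|k|^3(1+\mu^{-K}|k|)^j .
\end{equation}

\noindent\emph{Case 1: $|k|\le\mu^{1/2}$.}
Write $\mu\partial_\theta=[\partial_1,\cdot\,]-\mathfrak d_1$ and move the derivatives $\partial_1$ onto $\bu$ and $\bv$, where each costs a factor $|k|$. By \eqref{eq:deriv}, $|\partial_\theta^jI|\le C_j|k|^3(|k|/\mu)^j$. Since $I$ is periodic, $|I(0)-I(\pi)|\le C_j|k|^3\mu^{-j/2}$.

\medskip\noindent\emph{Case 2: $|k|>\mu^{1/2}$.}
On $\supp\chi\times U$ we have $\partial_3|x-y|\ge2c$. Let $\eta_3$ be the Fourier variable dual to $x_3$, and let $\bu_+$ and $\bv_+$ be the parts of $\bu$ and $\bv$ with $\eta_3/\nu\ge c$. Integration by parts in $x_3$ shows that $\bu-\bu_+$ and $\bv-\bv_+$ are $O(|k|^{-j})$ in $L^2$ for every $j$. The bounded function
\[
H(s)=\langle\bv_+(\cdot+s\mathbf e_3),\,W_\theta\,\bu_+(\cdot+s\mathbf e_3)\rangle
\]
has no frequencies in $(-2c|\nu|,2c|\nu|)$, and $|H^{(j)}|\le C\|\mathfrak d_3^jW_\theta\|$. Bohr's inequality gives $|H(0)|\le C_j|\nu|^{-j}\sup|H^{(j)}|$. By \eqref{eq:deriv},
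\[
|I(\theta)|\le C_j|k|^3(|k|^{-1}+\mu^{-K})^j\le C_j|k|^3\mu^{-j/2}.
\]

In both cases we also have $|I|\le C/|k|$. Combining the two bounds gives $|I(0)-I(\pi)|\le C_j\mu^{-j/8}$, uniformly in $\nu$. By Plancherel's theorem, $\delta(\ep_\mu^+,\ep_\mu^-)\le C_je^T\mu^{-j/8}$ for every $j$.
\end{proof}

\section{Conclusion}

With a one-sided aperture, the time domain inverse medium problem admits no H\"older estimate in the worst case. At almost every medium of the form \eqref{eq:random} it is H\"older stable, for any aperture, for any ray geometry, and on every compact subset of the region that the data can reach. The fine structure of the unknown medium supplies the echoes that make this possible.

The result has limits. We have not optimized the threshold $K\ge100$ or the exponent \eqref{eq:alpha}, and the constant $C$ comes from a compactness argument. Sources and receivers fill a small volume rather than a surface. The norm $\delta$ gives high frequencies a polynomial weight, so the theorem does not cover data produced by one fixed $C^\infty$ pulse. Permittivities with jumps and an unknown permeability are also not treated. Finally, our indicator tests pairs of rays rather than points, and we make no claim about the linear sampling method of \cite{LMS} itself. Whether the test can be made into a practical algorithm remains to be studied.

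\end{document}
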